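\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\def \Z {\mathbb Z}
\def \R {\mathbb R}
\def \eps {\varepsilon}
\def \word {\mathsf{w}}
\newcommand{\pr}[1]{\mathbb{P}\left(#1\right)}

\newtheorem{defi}{Definition}[section]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{theo}[defi]{Theorem}

\begin{document}

\title[The noise threshold of cellular automata]{The exact noise threshold for the ergodicity of cellular automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much noise a cellular automaton with a given neighborhood $V$ can withstand. Under uniform noise of level $\eps$, all such automata are ergodic if and only if $1-\eps$ is at most the critical probability of the oriented site percolation defined by $V$. This holds in every dimension, including dimension 1 with two neighbors. At each smaller noise level, both forms of non-ergodicity occur: several invariant measures, or a single one which fails to attract. With two letters and a large neighborhood, both occur on $\Z$ at every level $\eps<1$.
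\end{abstract}


\maketitle

\section{\bf{Introduction}}

Take a deterministic cellular automaton on $\Sigma^{\Z^d}$, with a finite alphabet $\Sigma$ and a finite neighborhood $V$. Run it in the presence of noise: at each step, each site is overwritten by a uniformly chosen letter with probability $\eps$. The result is a {\em Probabilistic Cellular Automaton (PCA)} with positive rates. It is the basic model of a homogeneous memory made of unreliable components. Its long-time behavior is of one of three kinds:
\begin{enumerate}
\item {\em coexistence}: there is more than one invariant measure;
\item the {\em intermediate case}: there is only one, but some initial law does not converge to it;
\item {\em ergodicity}: all initial laws converge to the same limit.
\end{enumerate}

How much noise does it take to force ergodicity? One bound is classical. Information cannot go through an overwritten site, so the PCA is ergodic as soon as the other sites do not percolate in space-time, see \cite{BMM} and \cite[Theorem 3.5]{MST}. This argument ignores the rule. It also ignores the main difficulty of a homogeneous memory, which is to remove arbitrarily large islands of plausible but wrong information.

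In the other direction, Toom \cite{toom} for $d\ge2$, and G\'acs \cite{gacs86,gacs01} for $d=1$, proved coexistence for suitable rules under small noise. In dimension 1, the noise allowed by the proof is extremely small, and the behavior of the example between the two regimes is unknown, see \cite{gray,MaST}. Exact noise thresholds are known for Boolean formulas \cite{ES}, and high fault rates were studied in \cite{MP} for automata on graphs of large degree.

Less is known about the intermediate case. Chassaing and Mairesse \cite{CM} showed that it occurs for a PCA on $\Z$ having some deterministic transitions, and asked whether it can occur with positive rates. Jahnel and K\"ulske \cite{JK14,JK15} built related examples in higher dimension, with interactions of unbounded range. T\"orm\"a \cite{torma} built a deterministic example. With positive rates, the invariant measure of an example cannot be a Bernoulli measure \cite{MT}.

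\medskip

We prove that the percolation bound is the exact answer, in all dimensions (Theorem \ref{th-main}). As soon as the sites spared by the noise percolate, some rule has coexistence, and another rule is in the intermediate case. For the two-neighbor line $V=\{-1,0\}$, the threshold is at least $1/4$, and numerically close to $0.2945$. In particular, the question of \cite{CM} has a positive answer at every noise level at which non-ergodicity is possible at all. These rules have large alphabets. If the neighborhood may be large instead, two letters are enough at any noise level (Theorem \ref{th-binary}).

\medskip

The proof has two parts. We first construct an auxiliary one-dimensional automaton, model $S$, which resists rare faults. We then show that a supercritical percolation cluster, however thin, can run model $S$ with faults as rare as we wish. No block structure has to be remembered in this second step, because all the translates of the simulation run at once.

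Model $S$ owes its architecture to G\'acs \cite{gacs86,gacs01}, who developed ideas of Kurdyumov and Tsirelson: colonies of cells simulate the automaton itself, and the noise is analyzed scale by scale. The program which reads its own text is used as in \cite{DRS}. The idea of getting a unique invariant measure from a sparse self-simulation is due to T\"orm\"a \cite{torma}, in the noiseless setting. We do not use G\'acs's theorem, since our faults are not adapted to the time filtration, and since we need to control all the invariant measures. What keeps the construction short is that model $S$ never decides between two competing structures: it erases both where they meet. The only non-elementary inputs are two theorems on oriented percolation, recalled in the next section.

\section{\bf{Noisy cellular automata}}

Let $\Sigma$ be a finite set and let $V$ be a finite subset of $\Z^d$. The {\em parents} of a space-time site $(x,t)\in\Z^d\times\Z$ are the sites of $(x+V)\times\{t-1\}$.

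\begin{defi}
Consider a \emph{rule} $g:\Sigma^V\to\Sigma$ and $\eps\in(0,1)$. Declare the space-time sites independently \emph{closed} with probability $\eps$, and \emph{open} otherwise. In the PCA $F_{g,\eps}$, an open site receives the image by $g$ of the letters of its parents, and a closed site receives an independent uniform letter.
\end{defi}

All the transition probabilities are at least $\eps/|\Sigma|$. A PCA acts continuously on probability measures, so each weak limit point of the Ces\`aro means of an orbit is invariant. The PCA is {\em ergodic} if all the orbits converge weakly to one measure.

Write $s\to s'$ if there is a path from $s$ to $s'$, going from parent to child, whose sites are all open except possibly $s$. Set $p=1-\eps$. The origin {\em percolates} if $0\to s$ for infinitely many $s$. Let $p_c(V)$ be the infimum of the $p$ for which this has positive probability.

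\begin{theo}\label{th-perco}
Assume that $V$ contains $0$ and generates $\Z^d$.

{\rm (a)} {\rm (\cite{BGri,BGray}, see \cite[Section 4]{HS}.)} If $p\le p_c(V)$, then a.s. the origin does not percolate.

{\rm (b)} {\rm (\cite[Theorem 1]{HS}.)} If $p>p_c(V)$, there is a non-empty open set $O\subset\R^d$ with the following property. A.s. on the event that the origin percolates, for all large $T$ and all $x\in TO\cap\Z^d$, if $s\to(x,T)$ for some $s\in\Z^d\times\{0\}$, then $0\to(x,T)$.
\end{theo}

\section{\bf{Statement of the main result}}

\begin{theo}\label{th-main}
Let $d\ge1$, let $V$ be a finite set which contains $0$ and generates $\Z^d$, and let $\eps\in(0,1)$.

{\rm (a)} If $\eps\ge1-p_c(V)$, then $F_{g,\eps}$ is ergodic for every alphabet and every rule $g$ with neighborhood $V$.

{\rm (b)} If $\eps<1-p_c(V)$, then on every large enough alphabet there are rules $g$ and $g'$ with neighborhood $V$ such that $F_{g,\eps}$ has several invariant measures, while $F_{g',\eps}$ has exactly one and is not ergodic.
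\end{theo}

Uniqueness is meant among all probability measures, translation invariant or not. Since $p_c(\{-1,0\})\le3/4$ by \cite{ligg95}, part (b) applies on the two-neighbor line to every $\eps<1/4$.

Part (a) is the classical half. Two realizations driven by the same noise agree at $(x,t)$ unless $s\to(x,t)$ for some $s$ at time $0$. By Theorem \ref{th-perco}(a) and the symmetry $s\mapsto-s$, the probability of this event tends to $0$ as $t$ grows. Part (b) is proved in Sections \ref{se-aux} to \ref{se-perco}.

The next two statements are proved in Section \ref{se-binary}. The first one gives non-ergodic PCA on $\{0,1\}^\Z$ whose transition probabilities are all as close to $1/2$ as we wish. The second one shows that the intermediate case has a non-empty interior.

\begin{theo}\label{th-binary}
For every $\eps\in(0,1)$, there are rules $g$ and $g'$ on $\{0,1\}^\Z$ such that $F_{g,\eps}$ has several invariant measures, while $F_{g',\eps}$ has exactly one and is not ergodic.
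\end{theo}

\begin{prop}\label{pr-open}
There are a one-dimensional rule $g$ and $\delta>0$ with the following property. Any PCA with the same alphabet and neighborhood, which on each input $u$ returns $g(u)$ with probability at least $1-\delta$, has exactly one invariant measure and is not ergodic.
\end{prop}

\section{\bf{An auxiliary model}}\label{se-aux}

\subsection{Required properties}
Model $S$ is a rule $S:A^5\to A$ with neighborhood $\{-2,\dots,2\}$. The alphabet $A$ has a {\em blank} letter $\circ$, with $S(\circ,\dots,\circ)=\circ$. The other letters are {\em live}. There are two versions of the model, {\em thick} and {\em thin}, which will give $g$ and $g'$ respectively.

We equip $\Z^2$ with the sup norm $|\cdot|$. A {\em diagram} is a map $y:\Z^2\to A$. It is {\em exact} at $z$ if
\[
y(z)=S(b_{-2},\dots,b_2),\qquad\mbox{where } b_j=y(z+(j,-1))\:.
\]
It is {\em sound} at $z$ if the same equality holds after some of the $b_j$, possibly none or all, are replaced by $\circ$. A random set $E\subset\Z^2$ is {\em $\delta$-sparse} if $\pr{J\subset E}\le\delta^{|J|}$ for every finite set $J$.

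\begin{theo}\label{th-S}
For each version there are $\delta>0$, an integer $Q\ge2$, a diagram $y^*$ which is exact everywhere, and a map $E\mapsto D(E)\supset E$, with the following properties. In the thick version, $y^*$ is live everywhere. In the thin version, it is live on the columns $\{-Q^k\}\times\Z$, $k\ge1$. If $E$ is $\delta$-sparse, $D=D(E)$, and $y$ is a random diagram which is sound outside $E$, then:
\begin{itemize}
\item[(i)] We have $\pr{z\in D}\le1/10$ for all $z$. A.s., $D$ contains no unbounded path with steps of length at most $20$.
\item[(ii)] If $y$ is blank at all times $t\le0$, then it is blank outside $D$.
\item[(iii)] Let $y^\circ$ be $y^*$ or the blank diagram. Assume that $y=y^\circ$ at all times $t\le0$, and that $y$ is exact at the sites at distance more than $150$ from $D$. Then $\pr{y(z)\ne y^\circ(z)}\le1/10$ for all $z$.
\item[(iv)] In the thin version, if the law of $(y,E)$ is invariant under a translation $\omega=(\omega_1,\omega_2)$ with $\omega_1\ne0$, then a.s. $y$ is blank outside $D$.
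\end{itemize}
\end{theo}

\subsection{Model $S$}
Set $K=10^7$, $Q=Km$, $U=72Q$, and $\Lambda=Q\Z\times U\Z$. The integer $m\ge10^5$ is fixed below. The model simulates itself with cells of width $Q$ and steps of duration $U$. Each simulated letter is stored in nine consecutive cells, and data travel in packets of width $m$.

\medskip

\noindent{\bf Packets.}
To each $o\in\Z^2$ we attach a family of packets, called the {\em colony} $o$. Its {\em class} is $o+\Lambda$. Its packet of type $\tau$ and age $a$ occupies the sites $o+(\xi_\tau(a)+i,a)$, where $i\in\{0,\dots,m-1\}$ is the {\em address}. The types are listed in Table \ref{ta-packets}. The scout makes three round trips of amplitude $10Q$. Its role is to prevent colonies of different classes from living side by side.

\begin{table}[hbt]
\centering
\begin{tabular}{l|c|c}
type $\tau$ & ages & offset $\xi_\tau(a)$\\
\hline
message $M_h$, $|h|\le10$ & $1\le a<11Q$ & $\mathrm{sgn}(h)\min(a,|h|Q)$\\
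home & $11Q\le a\le U$ & $0$\\
scout & $11Q<a\le71Q$ & $\mathrm{dist}(a-11Q,\,20Q\Z)$\\
filler $P_h$, $0\le h<K$ & $1\le a\le U+Q$ & $\min(a,hm)$
\end{tabular}
\medskip
\caption{The packets. Fillers exist only in the thick version.}\label{ta-packets}
\end{table}

The {\em predecessor} of a packet is the same packet at the previous age. At the first age, it is defined as follows. For a message or a filler of $o$, it is the home of $o-(0,U)$ at age $U$. For the scout of $o$, it is the home of $o$ at age $11Q$. The home of $o$ has 21 predecessors, the {\em messages to $o$}: these are the packets $M_{-h}$ of the colonies $o+(hQ,0)$, at age $11Q-1$. Note that they all rest at the position of the home from age $10Q$ on.

\medskip

\noindent{\bf Letters.}
A {\em token} is a quadruple $(\tau,a,i,\gamma)$, where the {\em symbol} $\gamma$ belongs to a finite set $\Gamma\supset\{0,1\}$ which does not depend on $m$. A token placed at $z$ belongs to the colony $z-(\xi_\tau(a)+i,a)$, and has the class of that colony. A {\em letter} is a set of tokens whose vectors $(\xi_\tau(a)+i,a)$ are congruent modulo $\Lambda$ and whose pairs $(\tau,a)$ are distinct. Thus the tokens at one site have the same class. The blank letter is the empty set. A packet is {\em complete} if its $m$ tokens are present.

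A {\em word} is an element of $A^{\{-4,\dots,4\}}$. It is blank if its nine letters are. A letter contains at most $2(K+23)$ tokens, so listing them in binary gives each word a code of $O(\log m)$ bits. A string of $m$ bits {\em spells} the word whose code it starts with, or the blank word if there is none. A string in which some bit is missing spells the blank word.

\medskip

\noindent{\bf The rule.}
The token with address $i$ of a packet is {\em enabled} if, in some predecessor, the tokens with addresses in $\{i-1,i,i+1\}\cap[0,m)$ are all present. The home is subject to two more conditions. At age $71Q+1$, the token with address $i$ of the scout at age $71Q$ must be present. At age $U$, the new symbol must be a bit. The symbols of the home are described below. Any other token copies the symbol at the same address in its predecessor.

All of this is read on the five parents of the site. The rule $S$ returns the set of enabled tokens if they all have the same class, and $\circ$ otherwise.

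\medskip

\noindent{\bf The computation.}
Consider 21 words $u=(u_h)_{|h|\le10}$. For $|l|\le6$, let $b_l$ be the letter which occurs at least six times among the nine letters $(u_{l-j})_j$, $|j|\le4$, or $\circ$ if there is none. Define the word $\Phi(u)$ by
\begin{equation}\label{eq-Phi}
\Phi(u)_j=S(b_{j-2},\dots,b_{j+2}),\qquad|j|\le4\:.
\end{equation}
The task of the home is to compute $\Phi$. At age $11Q$, its symbol at address $i$ records, on 21 tracks, the bits at address $i$ of the messages to $o$, with a dash where there is no bit. It also records the $i$-th binary digit of $m$, the $i$-th character of a string $\pi$, and whether $i$ is $0$ or $m-1$. The {\em input} $u_h$ is the word spelled on the track coming from $o+(hQ,0)$.

From then on, the symbols of the home form the tape of a fixed Turing machine, which starts at address $0$ and makes one step per unit of time. The machine scans the tape for dashes. It then runs $\pi$, as the program of a universal machine, on the data $(\pi,m,u)$. Last, it overwrites the tape with the code of the resulting word padded with zeros, or with a symbol other than a bit if this word is blank. After that the tape does not change.

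For any $\pi$ and $m$, this defines $S$, hence $\Phi$. There is an algorithm which computes $\Phi(u)$ from $(\pi,m,u)$ in time polynomial in $|\pi|+\log m$. Indeed, it handles a bounded number of tokens and consults the transition table of the Turing machine, but it never executes $\pi$. We let $\pi$ be this algorithm. We then fix $m$ so large that the machine fits on the tape and halts within $5m$ steps. With these choices, the home computes $\Phi(u)$.

\subsection{Links between two consecutive scales}
Fix a diagram $y$. Let $\word(z)$ be the word spelled by the home tokens of age $U$ and address $i$ at the sites $z+(i,0)$, $0\le i<m$. It is the {\em output} of the colony $z-(0,U)$. The {\em decoding} $y_1(z)$ is the letter which occurs at least five times among
\[
\word(z-(jQ,0))_j,\qquad|j|\le4\:,
\]
or $\circ$ if there is none. The restriction of $y_1$ to a class $c$ is again a diagram, once $c$ is identified with $\Z^2$ by a translation and a rescaling. We denote it by $y^c$. Set $R(z)=z+[-60Q,60Q]\times[-60U,60U]$.

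A set $B$ {\em hits} the colony $o$ if it meets the rectangle $o+[-Q/4,Q/4]\times[1,U]$, or a site of the scout of $o$.

\begin{lemm}\label{le-hit}
Let $B$ have diameter at most $Q/10$. It hits at most two of the colonies $o+(jQ,0)$, $j\in\Z$. If it does not hit $o$, it meets at most one of the messages to $o$, counting all their ages.
\end{lemm}

\begin{proof}
The rectangles are $Q/2$ apart, so $B$ meets at most one of them. The scouts have width $m$ and speed $1$, and are translates of each other by multiples of $Q$. So sites of different scouts are more than $Q/10$ apart. Outside the rectangle of $o$, a message to $o$ is still moving. The argument for scouts applies to two messages coming from the same side, and the rectangle separates two messages coming from opposite sides.
\end{proof}

\begin{lemm}\label{le-colony}
Let $B$ have diameter at most $Q/10$ and not hit $o$. Assume that $y$ is sound, except on $B$, along the home of $o$ and the messages to $o$. Assume that the home has a token at age $U$. Then it is complete at age $11Q$, the word $\Phi(u)$ is not blank, and the output is $\Phi(u)$ or blank. Moreover, each $b_l$ in \eqref{eq-Phi} is $\circ$ or $y_1(o+(lQ,0))$.
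\end{lemm}

\begin{proof}
A token at a sound site is enabled by tokens which are present, and its symbol is computed from theirs. The home does not meet $B$. So a home token of age $U$ has its whole backward cone present down to age $11Q$, and its symbol is the one computed by the machine. This symbol is a bit, which gives the first three claims.

If $u_h$ is not blank and the corresponding message avoids $B$, we trace its $m$ bits back and get $u_h=\word(o+(hQ,0))$. By Lemma \ref{le-hit}, at most one message meets $B$. So at least five of the six votes for a live letter $b_l$ appear in the definition of $y_1(o+(lQ,0))$.
\end{proof}

The next lemma says that soundness passes to the next scale, and that nothing lives far from a fault without being supported at the next scale.

\begin{lemm}\label{le-sound}
Assume that $y$ is sound on $R(z)\setminus B$, where $B$ has diameter at most $m/10$.

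{\rm (a)} The diagram $y^{z+\Lambda}$ is sound at $z$.

{\rm (b)} If $y(z)$ contains a token of class $c$, and $z$ is at distance more than $3m$ from $B$, then $y^c$ is live at some point of $R(z)$ which is at least $U$ steps earlier than $z$.
\end{lemm}

\begin{proof}
(a) We may assume that $y_1(z)$ is live. It is the $j$-th letter of the output of $z-(jQ,U)$ for five values of $j$. One of these colonies is not hit. Apply Lemma \ref{le-colony} to it.

(b) We follow a line of tokens backward from $z$. At a sound site, we pass to a predecessor which enables the current token, and we are free to change the address by $-1$, $0$ or $1$ within $[0,m)$. We stop at the third home token of age $U$. The colonies of these three tokens are within $41Q$ in space and $5U$ in time of $z$. So the line, and the messages to these colonies, lie in $R(z)$.

The line can be made to avoid $B$. Let $[t_1,t_2]$ be the time span of $B$. If the time of $z$ is at most $t_2+m$, every line stays within $2.2m$ of $z$ at the times $t\ge t_1$, so it avoids $B$. Otherwise, go down to time $t_2+m$ in any way. The position of our packet during $[t_1,t_2]$ is then determined. Indeed, only a home has several predecessors, and those share their position during $Q$ steps. The trajectories of the addresses $0$ and $m-1$ during $[t_1,t_2]$ are at distance at least $m-1-m/10$, so $B$ misses one of them. We use the $m$ available steps to move to that address, and keep it afterwards.

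The three colonies belong to three successive periods, so one of them, say $o$, is not hit. By Lemma \ref{le-colony}, its word $\Phi(u)$ is not blank. Hence some $b_l$ is live, and so is $y_1(o+(lQ,0))$.
\end{proof}

Say that $y$ is {\em $c$-clean} at a site if it is exact there and the five parents carry only tokens of class $c$. At such a site, a token is present if and only if it is enabled.

\begin{lemm}\label{le-exact}
Let $z\in c$, and assume that $y$ is $c$-clean on $R(z)\setminus B$.

{\rm (a)} If $B$ has diameter at most $Q/10$, then $y^c$ is exact at $z$.

{\rm (b)} If $B$ is empty and $z'\in z+[-2Q,2Q]\times[-2U,2U]$, then $y(z')$ is determined by the values of $y^c$ at the points of $R(z)$ which are not later than $z'$.
\end{lemm}

\begin{proof}
On clean sites, a complete message or scout stays complete, and an incomplete one disappears within $m$ steps. Consider a colony $o$ which is not hit. Each message to $o$ is complete or absent at its last age. So the home is complete or absent at age $11Q$. At age $U$ it holds the padded code of $\Phi(u)$, or is absent if $\Phi(u)$ is blank. Here $u_h=\word(o+(hQ,0))$ whenever that message avoids $B$.

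Measure space in units of $Q$ and time in units of $U$, with $z$ at the origin. We only need the words $\word(x,n)$ with $-4\le n\le0$ and $|x|\le4+10|n|$. One of the periods ending at the times $-3,-2,-1$ contains no point of $B$. Let $n_0$ be its end. In this period all the colonies read the same words. So there are letters $\hat y(x,n_0)$ such that
\begin{equation}\label{eq-coherent}
\word(x,n)=(\hat y(x+j,n))_{|j|\le4}
\end{equation}
for $n=n_0$. Extend $\hat y$ to later times by the rule $S$. By induction on $n$, \eqref{eq-coherent} holds for the output of each colony which is not hit. Indeed, by Lemma \ref{le-hit}, such a colony has at most three wrong inputs: two from colonies hit in the previous period, and one from a message meeting $B$. Six correct votes remain for each $b_l$. At each time at most two words are wrong, so $y^c=\hat y$ at $z$ and at its parents. This proves (a).

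For (b), the tokens at $z'$ belong to colonies $(x,n)$ with $|x|\le13$ and $n\ge-3$, which start before $z'$. Those of the colony $(x,n)$ are determined by the homes of age $U$ at the points $(x+h,n)$, $|h|\le10$. Since $B$ is empty, \eqref{eq-coherent} holds at these points with $\hat y=y^c$, and this determines those homes.
\end{proof}

\section{\bf{Model $S$ resists sparse faults}}\label{se-stable}

We now prove Theorem \ref{th-S}. Set
\[
\Lambda_k=Q^k\Z\times U^k\Z,\qquad|(x,t)|_k=\max(|x|/Q^k,\,|t|/U^k)\:,
\]
and let $d_k$ be the corresponding distance. Note that $|z|_{k+1}\le|z|_k/Q$. Given $y=y_0$, define $y_{k+1}:\Z^2\to A$ by decoding the restriction of $y_k$ to each coset of $\Lambda_k$. For $y_k$, the words sound, exact and clean refer to these restrictions, and the classes are the cosets of $\Lambda_{k+1}$. The values of $y_k$ at time $t$ depend only on those of $y$ at time $t$. Let $L_k$ be the set where $y_k$ is live.

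\subsection{Faults at all scales}
Set $E_0=E$. Let $E_{k+1}$ be the set of the $z\in\Z^2$ such that $\{z'\in E_k:|z'-z|_{k+1}\le200\}$ has $d_k$-diameter more than $m/10$. Define
\[
D_k=\bigcup_{j\ge k}\{z:\ d_j(z,E_j)\le4m\},\qquad D=D_0\:.
\]
Say that $z$ is {\em $k$-quiet} if $d_{j+1}(z,E_j)>300$ for all $j\ge k$. In that case
\begin{equation}\label{eq-quiet}
d_{k+1}(z,D_k)>299\:.
\end{equation}

\begin{lemm}\label{le-quiet}
There is $\delta>0$ such that, if $E$ is $\delta$-sparse, each $z$ is $0$-quiet with probability at least $9/10$, and is a.s. $k$-quiet for some $k$.
\end{lemm}

\begin{proof}
Partition $\Z^2$ into rectangles of size $Q^k\times U^k$, called $k$-boxes, and set $M=403^2QU$. We claim that each $k$-box has a list of at most $M^{2^{k+1}-2}$ sets, each made of $2^k$ points within $d_k$-distance $300$ of the box, such that $E$ contains one of these sets whenever $E_k$ meets the box.

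This is clear for $k=0$. If $E_{k+1}$ meets a $(k+1)$-box, then $E_k$ meets two $k$-boxes at $d_k$-distance more than $m/10-2$ from each other, among at most $M$ nearby ones. The sets listed for the first are disjoint from those listed for the second. We list their unions, which proves the claim.

It follows that $\pr{d_{j+1}(z,E_j)\le300}\le603^2QU\,(M^2\delta)^{2^j}$. Choose $\delta$ so that the sum over $j\ge0$ is at most $1/10$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-S}(i)]
The first claim follows from \eqref{eq-quiet}. For the second one, we show by induction that a path in $D\setminus D_{k+1}$, with steps of length at most $20$, has $d_k$-diameter at most $10m$.

Otherwise, shorten the path so that this diameter lies in $(10m,10m+20]$. The path avoids $E_{k+1}$, so its points in $D_k$ form a set of $d_k$-diameter at most $8m+m/10$. A stretch of the path which avoids $D_k$ has $d_{k-1}$-diameter at most $10m$ by induction, hence $d_k$-diameter at most $1$. (For $k=0$ there is no such stretch.) So the diameter is at most $8.1m+42$, a contradiction.

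If $z$ is $(k+1)$-quiet, the $d_k$-ball of radius $11m$ around $z$ avoids $D_{k+1}$. So no path in $D$ starting from $z$ can leave this ball.
\end{proof}

\subsection{Ancestry}

\begin{lemm}\label{le-chain}
Let $y$ be sound outside $E$. Then $y_k$ is sound outside $E_k$ for all $k$. If $z\in L_k\setminus D_k$, there are points $z_j\in L_j$, $j\ge k$, with $z_k=z$, such that for all $j\ge k$:
\begin{itemize}
\item $|z_j-z|_j\le61$, and $z_{j+1}$ is at least $U^{j+1}$ steps earlier than $z_j$;
\item $z_{j+1}\in z_j+\Lambda_j$, and the tokens of $y_j(z_j)$ have class $z_{j+1}+\Lambda_{j+1}$.
\end{itemize}
\end{lemm}

\begin{proof}
The first claim follows from Lemma \ref{le-sound}(a) by induction. Suppose that $z_j$ is constructed. Since $z\notin D_k$, we have $d_j(z_j,E_j)>4m-61>3m$ and $z_j\notin E_{j+1}$. Lemma \ref{le-sound}(b) provides $z_{j+1}$, with $|z_{j+1}-z|_{j+1}\le60+61/Q$.
\end{proof}

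The times of the points $z_j$ tend to $-\infty$. This proves Theorem \ref{th-S}(ii).

\subsection{The diagram $y^*$ and its stability}
Call $y$ {\em regular} if, for all $k$, $y_k$ is $\Lambda_{k+1}$-clean at each point of $\Lambda_k$. In that case $y_k$ is blank outside $\Lambda_k$, by induction. The blank diagram is regular.

\begin{lemm}
There is a regular diagram $y^*$ which is live on the columns $\{-Q^k\}\times\Z$, $k\ge1$, and is live everywhere in the thick version.
\end{lemm}

\begin{proof}
For $\eta\in A^\Z$, let $\psi(\eta)$ be the configuration which has, starting at each site $xQ$, a home of age $U$ holding the padded code of the word $(\eta_{x+j})_{|j|\le4}$, unless this word is blank. It has no other token. Let $y$ and $y'$ be the exact evolutions of $\psi(\eta)$ and $\eta$ from time $0$. All the tokens of $y$ have class $\Lambda$, and $\word(xQ,nU)=(y'(x+j,n))_{|j|\le4}$ by \eqref{eq-Phi}. In particular $y^\Lambda=y'$.

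Suppose that $y'(x,n)$ is live. Then $y$ is live on $\{(x+j)Q\}\times[nU,(n+1)U)$ for $|j|\le4$, thanks to the messages $M_0$ and the homes. In the thick version, the fillers also make $y$ live on $[xQ,(x+1)Q)\times[nU+Q,(n+1)U+Q]$.

Take $\eta$ live everywhere. By induction, the evolution of $\psi^n(\eta)$ is live on the columns $0,-Q,\dots,-Q^n$ during $[0,U^n)$. In the thick version, it is live everywhere during $[t_n,t_n+U^n)$, where $t_n=Q(U^n-1)/(U-1)<U^n/4$. Translate it in time by $-U^n/2$, which is a multiple of $U^{n-1}$. Let $y^*$ be a limit point as $n\to\infty$. It is regular, since each of the conditions involves finitely many sites and holds for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-S}(iii)]
{\em Step 1: $L_k\setminus\Lambda_k\subset D_k$.} Otherwise, Lemma \ref{le-chain} gives a point of $L_j\setminus\Lambda_j$ at a negative time. This is impossible, since $y^\circ$ is regular.

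{\em Step 2: $y_k$ is exact at each $z\in\Lambda_k$ with $d_k(z,D_k)>150$.} For $k=0$ this is the hypothesis. Assume it for $k$, and let $z\in\Lambda_{k+1}$ satisfy $d_{k+1}(z,D_{k+1})>150$. We claim that $y_k$ is $\Lambda_{k+1}$-clean at each $z'\in\Lambda_k$ such that
\begin{equation}\label{eq-clean}
|z'-z|_{k+1}\le60\quad\mbox{and}\quad d_k(z',E_k)>4m+150\:.
\end{equation}
Indeed, $d_k(z',D_k)>150$, so $y_k$ is exact at $z'$. The parents of $z'$ are outside $E_{k+1}$ and at $d_k$-distance more than $3m$ from $E_k$. If one of them carried a token of another class, Lemma \ref{le-sound}(b) would give a point of $L_{k+1}\setminus\Lambda_{k+1}$ within $d_{k+1}$-distance $121$ of $z$. Step 1 excludes this, and the claim is proved.

Since $z\notin E_{k+1}$, the points which satisfy only the first condition in \eqref{eq-clean} form a set of $d_k$-diameter at most $9m\le Q/10$. By Lemma \ref{le-exact}(a), $y_{k+1}$ is exact at $z$.

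{\em Step 3: if $z_0$ is $0$-quiet, then $y(z_0)=y^\circ(z_0)$.} Let $J_k$ be the set of the points of $\Lambda_k$ which are within $d_k$-distance $61$ of $z_0$ and not later than $z_0$. For large $k$, these points have non-positive times, so $y_k=y^\circ_k$ on $J_k$.

Assume that $y_{k+1}=y^\circ_{k+1}$ on $J_{k+1}$. Choose $z\in\Lambda_{k+1}$ with $|z-z_0|_{k+1}\le1$. By \eqref{eq-quiet}, the claim of Step 2 applies to $z$, and the second condition in \eqref{eq-clean} follows from the first. So Lemma \ref{le-exact}(b) applies to both $y_k$ and $y^\circ_k$, and they agree on $J_k$. Going down to $k=0$ gives the claim of Step 3. We conclude with Lemma \ref{le-quiet}.
\end{proof}

\subsection{Stationary diagrams}
In the thin version, one infinite hierarchy of colonies occupies a set of density zero. We must rule out that many hierarchies, aligned differently, add up to a positive density. This is where the scouts are used.

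\begin{lemm}\label{le-exclusion}
Let $y$ be sound outside $E$. Let $z,z'\in L_k$ differ by at most $Q^k$ in space and $U^k/2$ in time. If $z\notin E_k$, then $z-z'\in\Lambda_k$.
\end{lemm}

\begin{proof}
This is trivial for $k=0$. Assume it for $k$, and let $z,z'$ satisfy the hypotheses at rank $k+1$. Everything below takes place within $d_{k+1}$-distance $200$ of $z$, where $E_k$ has $d_k$-diameter at most $m/10$.

Five colonies of $y_k$ vote for $y_{k+1}(z)$. One of them, $o$, is not hit by the points of $E_k$ in its coset. Tracing its output back, we see that the tokens with address $0$ of its home and of its scout are present at all ages. Choose $o'$ in the same way for $z'$. These colonies differ by at most $9Q^{k+1}$ in space and $36Q\,U^k$ in time. Exchanging their names if needed, assume that $o'$ lies at a distance $e\ge0$ to the right of $o$.

The lifetime of the home of $o'$ covers the ages $[11Q,31Q]$ of $o$, or its ages $[51Q,71Q]$. During this round trip, the scout of $o$ has offset $\lfloor e/Q^k\rfloor\le9Q$ at two ages which differ by at least $2Q$. (At age $11Q$, use the home of $o$ in place of the scout.) One of the two corresponding sites with address $0$, say $s$, is outside $E_k$. The home of $o'$ has a token at a site $s'$ which differs from $s$ by less than $Q^k$ in space and at most $U^k/2$ in time. By induction $s-s'\in\Lambda_k$, so $s=s'$. The letter $y_k(s)$ thus contains tokens of both colonies. They have the same class, that is, $z-z'\in\Lambda_{k+1}$.
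\end{proof}

\begin{proof}[Proof of Theorem \ref{th-S}(iv)]
Fix $z$, and set $I=\{n\in\Z:z+n\omega\in L_0\setminus D\}$. This is a stationary random set. By the ergodic theorem, $|I\cap[0,N]|/N$ converges a.s., and the limit is a.s. positive on the event $\{0\in I\}$. It is enough to prove that the limit is $0$.

Set $N=\lfloor Q^{k+1}/|\omega_1|\rfloor$. Take $k$ so large that $z$ is $k$-quiet and $N|\omega_2|\le U^k$. For $n\in I\cap[0,N]$, apply Lemma \ref{le-chain} to $z'=z+n\omega$, and get points $z'_j$. The point $z'_{k+1}$ lies in the $d_{k+1}$-ball of radius $62$ around $z$. This ball avoids $E_{k+1}$, and is covered by $4\cdot10^4$ rectangles of size $Q^{k+1}\times U^{k+1}/2$. By Lemma \ref{le-exclusion}, the class $c=z'_{k+1}+\Lambda_{k+1}$ takes at most $4\cdot10^4$ values as $n$ varies.

Fix such a class, and measure space in units of $Q^k$ and time in units of $U^k$. The point $z'_k$ is a site of a packet of class $c$. It is within $61$ of $z'$, and its time is within $62$ of that of $z$. At a given time, the packets of class $c$ occupy at most three intervals of $m$ sites modulo $Q$: one at rest, one moving left and one moving right. A packet moves by at most one site from its predecessor. So the abscissa of $z'$ is within $200$ of the intervals occupied at the beginning of our time window.

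The abscissas of the points $z+n\omega$, $0\le n\le N$, lie in a segment of length $Q$. Those with $n\in I$ are covered by nine intervals of length $2m$ for each class, hence by $36\cdot10^4$ such intervals in all. Their total length is less than $Q/2$, so they leave a gap of length $10^{-6}Q$. Thus, for arbitrarily large $N$, the set $I$ misses $10^{-6}N-2$ consecutive integers of $[0,N]$. This forces its density to be $0$.
\end{proof}

\section{\bf{The percolation cluster runs model $S$}}\label{se-perco}

We prove Theorem \ref{th-main}(b). Let $p=1-\eps>p_c(V)$, and let $O$ be given by Theorem \ref{th-perco}. Choose a rational vector $v\ne0$ and an integer $N\ge1$ such that $(1-j/N)v\in O$ for $|j|\le2$. For an integer $T$ such that $Tv/N\in\Z^d$, embed $\Z^2$ in space-time by
\[
\iota(x,t)=\bigl((x/N+t)\,Tv,\ tT\bigr)\:.
\]
With $\omega=(-N,1)$, we have $\iota(\omega)=(0,T)$. One copy of model $S$ will run on each coset of $\iota(\Z^2)$. For $\zeta\in\Z^{d+1}$ and $|j|\le2$, set $\zeta_j=\zeta+\iota(j,-1)$. The letter attached to $\zeta$ is computed by all the sites of a box around $\zeta$, and is then broadcast along all open paths during $T$ steps.

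\subsection{The rule}
Let $b\le T$, and let $r$ be the largest norm of an element of $V$. Set
\[
\Delta=\{(x,0):|x|\le b\},\qquad W=\{(x,t):\ 0\le t<T,\ |x|\le b+rT\}\:.
\]
A {\em table} is a map $W\to A$. Let $\Sigma$ be an alphabet which contains the tables. Its other letters are read as the blank table. If $X_s$ is the letter at the site $s$, write $X_s[\zeta]$ for its entry of index $s-\zeta$, with $X_s[\zeta]=\circ$ if $s-\zeta\notin W$. Order $A$ totally, with $\circ$ as least element. Let $H_s[\zeta]$ be the maximum of $X_{s'}[\zeta]$ over the parents $s'$ of $s$. At an open site $s$, the rule returns the table given, for $s-\zeta\in W$, by
\begin{equation}\label{eq-rule}
X_s[\zeta]=\begin{cases}
S\bigl(H_s[\zeta_{-2}],\dots,H_s[\zeta_2]\bigr)&\mbox{if } s\in\zeta+\Delta\\
H_s[\zeta]&\mbox{if $s$ is strictly later than $\zeta$}\\
\circ&\mbox{otherwise}\:.
\end{cases}
\end{equation}
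Only relative positions are involved, so this is a rule with neighborhood $V$. We call it $g$ for the thick version, and $g'$ for the thin one.

A closed site is {\em forged} if its random letter is a table. A site $s$ is {\em fed} if $s'\to s$ for some $s'$ which is $T$ steps earlier. It {\em emits} if $s\to s'$ for some $s'$ which is $T$ steps later. Define
\[
Y(\zeta)=\max\{X_s[\zeta]:\ s\in\zeta+\Delta,\ s\mbox{ emits}\},\qquad\max\varnothing=\circ\:.
\]
Call $\zeta$ {\em good} if the following conditions, which involve only the noise, hold:
\begin{itemize}
\item[(G1)] each of the six boxes $\zeta+\Delta$, $\zeta_j+\Delta$ contains a site which is fed and emits;
\item[(G2)] if $s'\in\zeta_j+\Delta$ emits and $s\in\zeta+\Delta$ is fed, then $s'\to s$;
\item[(G3)] there is no forged site in $\zeta+\Delta$ or in the five sets $\zeta_j+W$.
\end{itemize}

\begin{lemm}\label{le-good}
If $\zeta$ is good, then $Y(\zeta)=S(Y(\zeta_{-2}),\dots,Y(\zeta_2))$. Moreover, for $s\in\zeta+\Delta$, the entry $X_s[\zeta]$ is $Y(\zeta)$ if $s$ is fed, and $\circ$ otherwise.
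\end{lemm}

\begin{proof}
Let $s\in\zeta+\Delta$. If $s$ is closed, it is not fed, and its entry is blank by (G3). Let $s$ be open. A path from $\zeta_j+\Delta$ to $s$ stays in $\zeta_j+W$ before its last step. So \eqref{eq-rule} and (G3) give
\[
H_s[\zeta_j]=\max\{X_{s'}[\zeta_j]:\ s'\in\zeta_j+\Delta,\ s'\to s\}\:.
\]
By (G2), this is $Y(\zeta_j)$ if $s$ is fed. It is $\circ$ otherwise. We conclude with (G1).
\end{proof}

The lemma assumes nothing on the entries in the boxes $\zeta_j+\Delta$. Even if they contradict each other, all the fed sites draw the same conclusion from them.

\begin{lemm}\label{le-sparse}
One can choose $b$ and $T$ such that, for all large $\Sigma$ and all $\zeta$, the set $E^\zeta=\{z\in\Z^2:\zeta+\iota(z)\mbox{ is not good}\}$ is $\delta$-sparse.
\end{lemm}

\begin{proof}
Whether a point is good depends on the noise within distance $CT$, where $C$ does not depend on $b\le T$ or on $\Sigma$. The map $\iota/T$ is a fixed injective linear map. So there is an integer $\rho$, independent of $b$, $T$ and $\Sigma$, such that the events $\{z\in E^\zeta\}$ are independent for $z$ in a coset of $\rho\Z^2$. Any finite set has a fraction at least $\rho^{-2}$ of its points in one coset. It is therefore enough to make each of the three conditions fail with probability less than $\delta^{\rho^2}/3$.

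Since $p>p_c(V)$, a site lies on a bi-infinite open path with positive probability. By ergodicity of the spatial shifts, $\Delta$ contains such a site with probability tending to $1$ as $b\to\infty$. This settles (G1), uniformly in $T$. Fix $b$.

Condition (G2) concerns a fixed number of pairs $(s',s)$. For each of them $s-s'=(x,T)$, where $x/T$ tends to $(1-j/N)v\in O$. The probability that $s'$ emits without percolating tends to $0$ as $T\to\infty$. By Theorem \ref{th-perco}(b), so does the probability that $s'$ percolates, $s$ is fed, and $s'\not\to s$. Fix $T$.

Last, a site is forged with probability at most $|A|^{|W|}/|\Sigma|$, which settles (G3).
\end{proof}

\subsection{Uniqueness for $g'$}
Let $\mu$ and $\mu'$ be invariant for $F_{g',\eps}$. Run two realizations with the same noise from $\mu\otimes\mu'$, and take a limit point of the Ces\`aro means. We get realizations $X$ and $X'$, indexed by all times, with marginals $\mu$ and $\mu'$, which are jointly stationary with their common noise.

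Fix $\zeta$, and set $y(z)=Y(\zeta+\iota(z))$ and $D=D(E^\zeta)$. The diagram $y$ is exact outside $E^\zeta$, and the law of $(y,E^\zeta)$ is invariant under $\omega$. By Theorem \ref{th-S}(iv), $y$ is blank outside $D$. Call {\em proposal} at $\zeta'$ the vector $(X_s[\zeta'])_{s\in\zeta'+\Delta}$. By Lemma \ref{le-good}, the proposal at $\zeta+\iota(z)$ is blank for $z\notin D$. The same holds for $X'$, with the same set $D$.

By \eqref{eq-rule}, the proposal at $\zeta$ is a function of the noise and of the proposals at the five points $\zeta_j$. So if the proposals of $X$ and $X'$ differed at $\zeta$, there would be an infinite backward path in $D$. Theorem \ref{th-S}(i) excludes this. Hence a.s. all the proposals agree. Together with the noise, they determine all the letters. So $X=X'$ and $\mu=\mu'$.

Let $C_\zeta$ be the event that the proposal at $\zeta$ has a live entry. It depends on finitely many sites at a single time. We have also shown that, in the stationary regime,
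\begin{equation}\label{eq-stat}
\pr{C_\zeta}\le\pr{0\in D}\le1/10\:.
\end{equation}

\subsection{Non-ergodicity}
Consider either version, and let $y^\circ$ be $y^*$ or the blank diagram. In each coset of $\iota(\Z^2)$, choose a base point $\zeta$ with time in $(-T,0]$, and set $Y^\circ(\zeta+\iota(z))=y^\circ(z)$. Take a noise indexed by all times. At the times $t\le0$, replace the first line of \eqref{eq-rule} by the value of $Y^\circ$. This defines $X$ at all times. The configuration at time $0$ is independent of the later noise, so from then on $X$ is a realization of the PCA.

For a base point $\zeta$, set $y(z)=Y(\zeta+\iota(z))$ at positive times, and $y=y^\circ$ at the other times. If $\zeta'$ is good and has its time in $(0,T]$, then $Y(\zeta'_j)=Y^\circ(\zeta'_j)$ by (G1) and (G3). So $y$ is exact outside $E^\zeta$. At a good point of positive time, the proposal has a live entry if and only if $Y$ is live. Theorem \ref{th-S}(i) and (iii) give, for $z$ of positive time,
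\begin{equation}\label{eq-memory}
\pr{C_{\zeta+\iota(z)}}\ge4/5\ \mbox{ if $y^\circ(z)$ is live},\qquad\pr{C_{\zeta+\iota(z)}}\le1/5\ \mbox{ otherwise}\:.
\end{equation}

In the thick version, the two choices of $y^\circ$ give two orbits. A fixed local event has probability at least $4/5$ along the first one, and at most $1/5$ along the second one. Their Ces\`aro means yield two different invariant measures of $F_{g,\eps}$.

In the thin version, take $y^\circ=y^*$. Infinitely many of the integers $-Q^k$ are congruent to one $x_0$ modulo $N$. So $y^*$ is live at $z_n=(x_0,0)+n\omega$ for infinitely many $n>0$. The points $\zeta+\iota(z_n)=\zeta+\iota(x_0,0)+(0,nT)$ all have the same spatial position. By \eqref{eq-stat} and \eqref{eq-memory}, the orbit does not converge to the invariant measure of $F_{g',\eps}$. Theorem \ref{th-main} is proved. \qed

\medskip

\noindent{\bf Remark.}
A single rule has coexistence at all the noise levels in $(0,\eps]$. Indeed, the probabilities of (G1) and (G2) are polynomials in the noise level. So parameters $(v,N,b,T)$ which suit one level suit the nearby ones, and finitely many choices cover $[0,\eps]$. Run the corresponding rules side by side, on tuples of tables, inside a large alphabet.

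\section{\bf{Two letters and arbitrary noise}}\label{se-binary}

\begin{proof}[Proof of Theorem \ref{th-binary}]
On two letters, the noise amounts to flipping each bit independently with probability $\eps/2<1/2$. We represent each live letter $a$ by a codeword $c_a\in\{0,1\}^n$, and set $N=2n$. A row is {\em legal} if it consists of zeros and of codewords whose starting points are at least $N$ apart. A window of length $n$ in a legal row shows one of at most $2n|A|$ {\em patterns}: zeros only, or one shifted codeword padded with zeros.

Choose the codewords independently and uniformly. The sum modulo $2$ of $c_a$ and of any other pattern is then uniform. (For a non-trivial shift of $c_a$, this sum is the image of $c_a$ by an invertible triangular map.) So for large $n$, we can fix codewords such that each $c_a$ differs from every other pattern in at least $n/4$ places.

A window is {\em read} as $a$ if it is strictly closer to $c_a$ than to every other pattern, and as $\circ$ if there is no such $a$. It is {\em corrupted} if, for some $c_a$ and some other pattern, the noise flips at least half of the places where they differ. By Hoeffding's inequality, this has probability at most $2n|A|^2e^{-(1-\eps)^2n/8}$. In a noisy legal row, an uncorrupted window is read as $a$ if it carried $c_a$, and as $\circ$ if it carried no unshifted codeword.

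The rule is the following. Read the window starting at each site. At the site $x$, propose the image by $S$ of the letters read at $x+(j-1)N$, $|j|\le2$. Replace a live proposal by $\circ$ if there is another live proposal at distance less than $N$. Call $Y(x,t)$ the result at time $t$. Output the legal row which carries the codeword of each live $Y(x,t)$, starting at $x$.

Set $\iota(x,t)=((x+t)N,t)$ and $\omega=(-1,1)$, so that $\iota(\omega)=(0,1)$. For $0\le e<N$, set $y^{(e)}(z)=Y(\iota(z)+(e,0))$. Let $E$ be the set of the $z$ such that a window of the previous time, starting within $5N$ of $\iota(z)$, is corrupted. Its range of dependence does not depend on $n$. So, as in Lemma \ref{le-sparse}, it is $\delta$-sparse for large $n$. We also take $n$ so large that a window is corrupted with probability at most $1/10$. All the diagrams $y^{(e)}$ are sound outside $E$.

In the thin version, consider two jointly stationary realizations with the same flips. By Theorem \ref{th-S}(iv), all their diagrams are blank outside $D$. A disagreement between their values of $Y$ requires a disagreement one step earlier, within distance $5N$. This would give an infinite backward path in $D$ with steps of length at most $7$. So the invariant measure is unique. Under this measure, the window starting at $0$ is read as a live letter with probability at most $1/5$.

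Now, in either version, prescribe $y^{(0)}=y^\circ$ at the times $t\le0$, the other diagrams being blank at these times. By Theorem \ref{th-S}(ii), the diagrams $y^{(e)}$, $e\ne0$, are blank outside $D$. Suppose that $z\notin E$ and that the proposal at $\iota(z)$ is cancelled. The competing proposal has a live parent in some $y^{(e)}$, $e\ne0$, within distance $3$ of $z$. So $y^{(0)}$ is exact at distance more than $3$ from $D$. By Theorem \ref{th-S}(iii), the window at $\iota(z)$ is read as $y^\circ(z)$ with probability at least $4/5$. Apply this to the points $z=t\omega$. In the thick version, we get two invariant measures as before. In the thin version, the times $t=Q^k$ show that there is no convergence.
\end{proof}

\begin{proof}[Proof of Prop. \ref{pr-open}]
Let $g$ be the thin rule $S$, used with the neighborhood $\{-3,\dots,1\}$. Drive the PCA by independent uniform variables on $[0,1]$, so that it follows $g$ when the variable exceeds $\delta$. The diagram $y(x,t)=X_{(x+t,t)}$ is exact outside a $\delta$-sparse set which depends only on these variables. Theorem \ref{th-S}(iv) and (i), with $\omega=(-1,1)$, give uniqueness as above. They also show that a site is live with stationary probability at most $1/10$. Starting from $y^*(\cdot,0)$, the origin is live at the times $Q^k$ with probability at least $9/10$, by Theorem \ref{th-S}(iii).
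\end{proof}

\subsection*{Conclusion}

Our examples need either a large alphabet or a large neighborhood, and we do not know the threshold when both are fixed. For two letters and two neighbors on $\Z$, it is expected that any positive noise forces ergodicity. This is still open, as is its continuous-time counterpart \cite{GM}.

Continuous time raises a second question. There, the percolation bound becomes a comparison with a contact process. Is that comparison also sharp for coexistence? Model $S$ relies on synchronous updates, so our proof does not answer this.

\end{document}
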